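# The exact growth rate of least areas under three-dimensional Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bamler proved that the infimal area $A(t)$ of a 2-complex with $n$ faces in a three-dimensional Ricci flow satisfies $\limsup A(t)/t\le 4\pi n$. We show that $A(t)/t$ converges, and we compute the limit from the geometric decomposition. The limit does not depend on the initial metric. On graph manifolds it is at most $2\pi n$, and this constant is sharp. The main step is to prove, without symmetry or diameter assumptions, that every two-dimensional blowdown limit is a hyperbolic orbifold.

## 1. Introduction

Let $M$ be a closed, connected, orientable 3-manifold with a smooth Ricci flow $g_t$ defined for all large $t$. Then $M$ is aspherical. Every Ricci flow with sufficiently precise surgery eventually consists of such flows [B0, Theorem 1.1].

Let $V$ be a finite 2-dimensional simplicial complex with $n$ faces. Maps from $V$ are continuous and smooth on each closed simplex. For $f_0:V\to M$ put
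$$A(t)=\inf\{\operatorname{area}_{g_t}f: f\simeq f_0\}.$$

### Previous results

For a closed incompressible surface $V$, Hamilton's argument [H, §11] gives $\limsup A(t)/t\le 8\pi|\chi(V)|$. Bamler [B, Proposition 5.5] proved a monotonicity formula for arbitrary complexes, which yields
$$\limsup_{t\to\infty}A(t)/t\le 4\pi n. \tag{1.1}$$
An extra term appears when boundary values are prescribed. To my knowledge (1.1) is the best general bound, and the limit was not known to exist.

More can be deduced when the long-time geometry is known. It is known if $M$ is hyperbolic, by Perelman's work [KL], and if $M$ has flat, Nil or Sol type, by a recent theorem of Lott [L2]. For Seifert manifolds with hyperbolic base it is known under the assumption $\operatorname{diam}=O(\sqrt t)$ [L1], and for warped products [LS]. Lott [L2, §1.4] notes that the general case is open even for $S^1$-invariant flows on circle bundles. Bamler [B0, Question 1.8] asked whether the bases of the collapsing Seifert pieces approach a standard geometry.

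### New results

Suppose that $\pi_1M$ is not virtually solvable. The geometric decomposition [AFW, Chapter 1] cuts $M$ along a union $\mathcal T$ of incompressible tori and one-sided Klein bottles. The complement consists of:

- a possibly disconnected or empty manifold $H$ with a complete finite-volume metric $g_H$ of curvature $-\frac14$;
- Seifert pieces $S_j$, whose base orbifolds $O_j$ have orbifold Euler characteristic $\chi(O_j)<0$.

Choose a regular fibre $c_j\subset S_j$. In the cusps write
$$g_H=4z^{-2}dz^2+z^2g_{\rm flat},\qquad 0<z\le1 .$$
We place $H$ in $M$ so that these product coordinates come from a tubular neighbourhood of $\mathcal T=\{z=0\}$ that misses the $c_j$. For $f:V\to M$ transverse to the $c_j$ on every simplex, define
$$\mathcal A(f)=\operatorname{area}_{g_H}\big(f|_{f^{-1}(H)}\big)+4\pi\sum_j|\chi(O_j)|\;\#f^{-1}(c_j),\qquad \mathcal A[f_0]=\inf_{f\simeq f_0}\mathcal A(f).$$
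If $\pi_1M$ is virtually solvable, set $\mathcal A[f_0]=0$.

**Theorem A.** *For every such flow and every $f_0:V\to M$,*
$$\lim_{t\to\infty}\frac{A(t)}t=\mathcal A[f_0].$$

**Corollary B.** *If $M$ has no hyperbolic piece, then $\lim A(t)/t\le2\pi n$. The constant $2\pi$ is optimal.*

**Theorem C.** *Suppose that $t_i\to\infty$ and that $(M,t_i^{-1}g_{t_i},x_i)$ converges in the pointed Gromov–Hausdorff sense to a two-dimensional space. Then this space is a complete finite-area orbifold $(B,h)$ of constant curvature $-\frac12$. The lifted flows $t_i^{-1}\tilde g_{st_i}$ subconverge to a flow that is locally $s\,h+dv^2$.*

Section 8 extends Theorem A to boundary values that move with the hyperbolic pieces. We do not treat arbitrary moving boundaries or change Bamler's finite-time monotonicity formula. Theorem C identifies the limiting geometry in Bamler's question, but does not assert that the limit is unique.

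The proof builds on Bamler's structure theorem, recalled in §2. Sections 3 and 4 analyse the two- and one-dimensional blowdown limits. Sections 5–7 deduce Theorem A.

### Two cases that follow from known results

If $M$ is hyperbolic, Theorem A follows from the convergence of $t^{-1}g_t$ and Mostow rigidity.

If $\pi_1M$ is virtually solvable, then by [L2, Theorem 1.1] the rescaled manifolds converge to a point, a circle or a compact interval. The lifted flows converge to the flat, Nil or Sol expander. On these, $-\operatorname{tr}_\Pi\operatorname{Ric}\le\frac1{2t}$ for every tangent plane $\Pi$. Hence $\operatorname{area}_{g_t}f_0=O(t^{2/3})$.

In both cases Theorem C is vacuous. **From now on $M$ is not hyperbolic and $\pi_1M$ is not virtually solvable.** We write $\bar g_t=t^{-1}g_t$ and $\bar A(t)=A(t)/t$.

## 2. Blowdown limits

We use two known theorems.

**Theorem 2.1** (Bamler [B0, Corollary 1.2 and Theorem 1.4(e)]). *We have $|\mathrm{Rm}|\le C/t$. There is a constant $A_0$, and for each $\mu>0$ there are $a_\mu,\Lambda_\mu>0$, such that the following holds for large $t$. There is a metric $g'$ that is $(1+\mu)$-bilipschitz to $\bar g_t$ and $\mu$-close to it in $C^{[1/\mu]}$, and $M$ is a union of pieces of three kinds.*

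- *Disjoint necks. Each is $T^2\times I$ or a twisted $I$-bundle over the Klein bottle, and has diameter greater than $1/\mu$. On a neck $g'$ is locally $T^2$-invariant. The orbits are incompressible, have diameter less than $\mu$, and have second fundamental form bounded by $\Lambda_\mu$.*
- *Complementary components that are $o(1)$-close to horospherical truncations of the components of $H$.*
- *Complementary components of diameter at most $\Lambda_\mu$ that are Seifert fibred by local isometric circle actions. The fibres have diameter $o(1)$. Their geodesic curvatures and the curvatures of the bases are bounded by $\Lambda_\mu$. Each base has only cone singularities and has area at least $a_\mu$. The total area of the bases is at most $A_0$.*

**Theorem 2.2** (Hamilton, Perelman; see [KL, Proposition 90.1]). *There is a smooth family of embeddings $\iota_t$ into $M$ of subsets exhausting $H$ such that, on compact sets, $\iota_t^*\bar g_t\to g_H$ smoothly and $t|\partial_t\iota_t|_{\bar g_t}\to0$. The complement of the image of $\iota_t$ collapses as $t\to\infty$.*

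By uniqueness of the geometric decomposition, Mostow–Prasad rigidity and Waldhausen's theorem, we may assume that $\iota_t$ is isotopic to the inclusion on compact cores of $H$.

The next proposition restates these results in terms of limits.

**Proposition 2.3.** *Let $t_i\to\infty$ and $x_i\in M$, and put $g^i_s=t_i^{-1}g_{st_i}$.*

*(a) A subsequence of $(\tilde M,g^i_s,\tilde x_i,\pi_1M)$ converges smoothly and equivariantly to $(X,g_s,x,G)$. Here $g_s$, $0<s<\infty$, is a complete Ricci flow and $G$ is a closed group of isometries. The spaces $(M,\bar g_{t_i},x_i)$ converge to $Y=X/G$. The set of all such limits is compact, and is invariant under parabolic rescaling and change of base point.*

*(b) The isotropy groups have uniformly bounded finite order. The orbifold $Y$ has dimension 1, 2 or 3, and the Lie algebra $\mathfrak g$ of $G$ is abelian of dimension $3-\dim Y$. For $\xi\in\mathfrak g$ we have, pointwise,*
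$$|\nabla^k\mathrm{Rm}|\le C_ks^{-1-k/2},\qquad|\nabla^k\xi|\le C_ks^{-k/2}|\xi|. \tag{2.1}$$

*(c) Over compact subsets of $Y$, the Gromov–Hausdorff approximations can be taken to be orbifold fibrations $p_i$ whose lifts converge smoothly to $X\to Y$. If $\dim Y=3$, then $Y$ is a component of $H$ and we take $p_i=\iota_{t_i}^{-1}$. If $\dim Y=2$, the $p_i$ are Seifert fibrations and $Y$ has only cone singularities. If $\dim Y=1$, the generic fibres are incompressible tori.*

*(d) Two-dimensional limits at mutually diverging base points have total area at most $A_0s$ at time $s$.*

*Proof.* Fix a small $\mu$. By a *slab* we mean a region $T^2\times I$ of unit width in a neck or in a cusp of a hyperbolic piece. It carries an invariant metric that is 2-bilipschitz to $\bar g_t$ and whose orbits have bounded second fundamental form.

(a) Every point lies at bounded distance from a slab, a Seifert piece, or a fixed compact part of $H$. A slab lifts to $\mathbb R^2\times I$ in $\tilde M$. The fibres of a Seifert piece lift to lines, and its base has area at least $a_\mu$. So in each case a ball of bounded radius in $\tilde M$ has volume bounded below. Volume comparison and the Cheeger–Gromov–Taylor estimate then bound the injectivity radius of $(\tilde M,\bar g_t)$ from below. Now apply Shi's estimates, Hamilton's compactness theorem and equivariant compactness [FY, §3]. The set of limits is closed by a diagonal argument.

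(b) The space $Y$ is not a point, by Gromov's almost flat manifold theorem. If $\dim Y=3$, Theorem 2.2 applies.

If $\dim Y=2$, then $\dim G=1$. An infinite isotropy group would force the identity component $G_0$ to be a circle. The deck transformations close to $G_0$ would then form a nontrivial finite group. This is impossible because $M$ is aspherical.

Suppose $\dim Y=1$. The bases of the Seifert pieces have bounded curvature, boundary curvature and diameter, and area at least $a_\mu$. They do not collapse, so $x_i$ lies deep in a union of necks and cusps. Let deck transformations $\gamma_i$ converge to an element fixing $x$. Then $\gamma_i^2$ is a translation of a lifted slab and moves $\tilde x_i$ by $o(1)$. By the bound on second fundamental forms it moves the whole slab by $o(1)$, so $\gamma_i^2\to1$. The isotropy group therefore has exponent at most 2 and is finite. Small elements of $G_0$ are squares of small elements, hence limits of translations, so $G_0$ is abelian.

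If the isotropy orders or the ratios $|\nabla\xi|/|\xi|$ at $s=1$ were unbounded, compactness would give a limit with infinite isotropy. The higher derivative bounds follow from $\nabla^2\xi=\mathrm{Rm}*\xi$.

(c) This is the equivariant fibration theorem [CFG, §2] applied to frame bundles. When $\dim Y=2$, orientability of $M$ excludes mirrors. When $\dim Y=1$, a generic fibre is a torus of small diameter that cuts a fixed-size portion of a neck or cusp into two parts of definite size. It is therefore homologous there to an orbit, and hence incompressible.

(d) Fix compact subsets of the limits. For small $\mu$ and large $i$, their preimages miss the hyperbolic pieces. They also miss the necks, since a torus of diameter less than $\mu$ meeting them would lie in a solid torus. So they lie in Seifert pieces, whose bases converge there without collapse, up to the factor $1+\mu$. Their total area at $s=1$ is thus at most $(1+\mu)^2A_0$. Let $\mu\to0$, exhaust the limits, and rescale. ∎

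## 3. Two-dimensional limits: proof of Theorem C

Let $(B,h_s)=X/G$ be a two-dimensional limit, with Gauss curvature $K$. Differential operators refer to $B$ unless marked with $X$, and $|D|$ denotes the area of $D$.

Let $\xi$ span $\mathfrak g$. Put $u=\log|\xi|$, $e=\xi/|\xi|$ and $\omega=de^\flat(e_1,e_2)$, where $e_1,e_2$ is a horizontal orthonormal frame. Then $du$ and $\omega^2$ descend to $B$. The standard submersion formulas are
$$\operatorname{Ric}(e,e)=\tfrac12\omega^2-\Delta u-|du|^2,\qquad \operatorname{Ric}_{\rm hor}=(K-\tfrac12\omega^2)h-\nabla^2u-du\otimes du, \tag{3.1}$$
and $\Delta_X=\Delta+\nabla u\cdot\nabla$ on invariant functions. By (2.1), $K$, $du$, $\omega^2$ and all their derivatives satisfy scale-invariant bounds.

Mollifying distance functions on $X$ gives cutoff functions that exhaust $B$ and have uniformly bounded first and second derivatives. Since $|B|\le A_0s$, we may integrate by parts whenever the quantities involved are bounded. In particular,
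$$k=-2\int_BK\,dA$$
is independent of $s$, because $\partial_s(K\,dA)$ is a divergence.

### 3.1. A Gauss–Bonnet inequality

By a *domain* we mean a compact suborbifold $D$ whose boundary is smooth and avoids the cone points. Put
$$b(D)=\int_{\partial D}\big(s^{-1/2}+|\kappa|\big),$$
where $\kappa$ is the geodesic curvature. This quantity is scale invariant. At $s=1$, for smooth compactly supported $\psi\ge0$, the coarea formula gives
$$\int_0^\infty b(\{\psi\ge\sigma\})\,d\sigma\le\int_B\big(|\nabla\psi|+|\nabla^2\psi|\big)\,dA. \tag{3.2}$$

**Lemma 3.1.** *There is $\delta>0$ such that, at every time, each connected domain $D$ with $b(D)\le\delta$ has $\chi(D)\le0$.*

*Proof.* If $\partial D=\emptyset$, then the aspherical manifold $M$ is Seifert fibred over $D$, so $\chi(D)\le0$.

Otherwise suppose the lemma fails, and rescale the counterexamples to time 1. We obtain discs $D_l$, each with at most one cone point, with $b(D_l)\to0$. Cone orders are bounded, so Gauss–Bonnet gives $\int_{D_l}K\,dA\ge c>0$. Since $K$ is bounded, the areas of the $D_l$ are bounded below, and so are their diameters in $B$.

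By Proposition 2.3(c) there are times $t_l\to\infty$ and solid tori $N_l\subset(M,\bar g_{t_l})$ with
$$\operatorname{diam}N_l\ge c'>0,\qquad \operatorname{diam}\partial N_l\to0.$$
Take a limit based on $\partial N_l$, and let $W_l$ be the preimage of a small fixed ball about its base point. Then $W_l$ has diameter less than $c'$ and contains $\partial N_l$ in its interior. It is a ball, a solid torus, $T^2\times I$, or a twisted $I$-bundle over the Klein bottle.

The torus $\partial N_l$ cannot separate the two boundary components of $T^2\times I$. If it did, it would map with degree $\pm1$ to $T^2$ and so be incompressible in $M$. Hence one side of $\partial N_l$ lies in $W_l$. That side is not $N_l$, by the diameter bounds. So $W_l$ contains $\overline{M\setminus N_l}$, whose fundamental group surjects onto $\pi_1M$. This makes $\pi_1M$ virtually abelian, a contradiction. ∎

**Lemma 3.2.** *If $\Omega$ is a domain with $b(\Omega)<\delta$, then $-2\int_\Omega K\,dA\le k+2b(\Omega)$.*

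*Proof.* Applying (3.2) to the cutoff functions gives an exhaustion of $B$ by domains $\Omega'$ with $b(\Omega')\to0$. By Lemma 3.1, all components of $\overline{\Omega'\setminus\Omega}$ eventually have $\chi\le0$. Gauss–Bonnet gives $\int_{\Omega'\setminus\Omega}K\,dA\le b(\Omega)+b(\Omega')$. Pass to the limit. ∎

### 3.2. Entropy

We use Lott's reduction [L1] of the expander entropy of Feldman, Ilmanen and Ni [FIN]. The new point is that Lemma 3.2 gives a sharp lower bound for the entropy as $s\to0$.

For $0<s\le1$, define $\rho=e^{-\varphi}$ by requiring that $e^{-u}\rho$ solve the conjugate heat equation on $X$, with $\rho=1/|B|$ at $s=1$. As an equation for $\rho$ this is linear, and its coefficients are $G$-invariant and bounded with all derivatives on each $[s_0,1]$. Its bounded solution is therefore $G$-invariant, and $\varphi$ is bounded with all derivatives on each $[s_0,1]$.

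Put $d\nu=\rho\,dA$. Since $\partial_s(e^udA)=-\operatorname{scal}e^udA$, integration by parts gives
$$\frac d{ds}\int\psi\,d\nu=\int(\partial_s-\Delta_X)\psi\,d\nu \tag{3.3}$$
for invariant $\psi$ that are bounded with their derivatives. In particular, $\nu$ is a probability measure.

Put $F=\varphi+u$, $Q=\operatorname{Ric}+\nabla_X^2F$, $\Delta_\varphi=\Delta-\nabla\varphi\cdot\nabla$ and $\tau=\Delta_\varphi u$. By (3.1) and $\nabla_ee=-\nabla u$,
$$Q(e,e)=\tfrac12\omega^2-\tau,\qquad Q_{\rm hor}=(K-\tfrac12\omega^2)h-du\otimes du+\nabla^2\varphi .$$
Define
$$\mathcal F=\int\operatorname{tr}Q\,d\nu=\int\big(2K-\tfrac12\omega^2-|du|^2+|d\varphi|^2\big)d\nu,\qquad\mathcal W=s\mathcal F+\int\log(s\rho)\,d\nu.$$

Perelman's pointwise identity [P, §§1 and 9] states that
$$(-\partial_s-\Delta_X+\operatorname{scal})\big[(2\Delta_XF-|dF|^2+\operatorname{scal})e^{-F}\big]=-2|Q|^2e^{-F}.$$
It gives $\mathcal F'=2\int|Q|^2d\nu$. We also have
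$$(\partial_s-\Delta_X)F=-2\Delta_XF+|dF|^2-\operatorname{scal},\qquad(\partial_s-\Delta_X)u=-\tfrac12\omega^2 .$$
So (3.3) gives $\frac d{ds}\int\varphi\,d\nu=-\mathcal F+\frac12\int\omega^2d\nu$. Using $\int\tau\,d\nu=0$ and completing the square, we obtain
$$\mathcal W'\ge\int\Big(2s\Big|Q_{\rm hor}+\frac h{2s}\Big|^2+2s\,Q(e,e)^2+\frac12\omega^2\Big)d\nu. \tag{3.4}$$

By (2.1), $s\mathcal F\ge-C$. By Jensen's inequality, $\int\log(s\rho)\,d\nu\ge-\log A_0$. So the limit $\mathcal W(0^+)$ is finite.

**Lemma 3.3.** *We have $k>0$ and $\mathcal W(0^+)\ge-1-\log k$.*

*Proof.* Choose $s_l\to0$ with $s_l\mathcal W'(s_l)\to0$, and rescale each $s_l$ to 1. We suppress the index $l$ and write $\|\cdot\|$ for the $L^2(\nu)$ norm. Put
$$Z_0=(K+\tfrac12)h-du\otimes du,\qquad Z=Z_0+\nabla^2\varphi.$$
The tensor $Z_0$ is bounded in $C^1$, uniformly in $l$. By (3.4), $\|\omega\|$, $\|\tau\|$ and $\|Z\|$ tend to 0. In particular $\|\nabla^2\varphi\|$ is bounded.

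The contracted Bianchi identity gives
$$2\big(\operatorname{div}Z-Z(\nabla\varphi,\cdot)\big)=d\big(\operatorname{tr}Z+\Delta_\varphi\varphi-\varphi\big)-2\tau\,du.$$
Pairing with $\nabla\varphi$ and integrating, we get
$$\|\Delta_\varphi\varphi\|^2+\|d\varphi\|^2=\int\big(2\langle Z,\nabla^2\varphi\rangle-\operatorname{tr}Z\;\Delta_\varphi\varphi-2\tau\langle du,d\varphi\rangle\big)d\nu.$$
By Cauchy–Schwarz, $\|d\varphi\|\to0$. Another integration by parts gives
$$\|Z_0\|^2=\int\big(\langle Z_0,Z\rangle+\langle\operatorname{div}Z_0,d\varphi\rangle-Z_0(\nabla\varphi,\nabla\varphi)\big)d\nu\longrightarrow0.$$
Hence $\|\nabla^2\varphi\|\to0$. The eigenvalues of $Z_0$ are $K+\frac12$ and $K+\frac12-|du|^2$. It follows that $\mathcal F\to-1$ and
$$\int\big(|\nabla\rho|+|\nabla^2\rho|+|2K+1|\rho\big)\,dA\to0. \tag{3.5}$$

Multiplying $\rho$ by a sufficiently large cutoff for each $l$, we obtain compactly supported functions $0\le\psi\le\rho$ that satisfy (3.5) and $\int\psi\,dA\to1$. Fix a small $\sigma>0$. By (3.2) there are levels $\sigma_l\in[\sigma/2,\sigma]$ such that $\Omega=\{\psi\ge\sigma_l\}$ is a domain and $b(\Omega)\to0$. Also $\int_\Omega|2K+1|\,dA\to0$. Lemma 3.2 and the area bound now give
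$$|\Omega|\le k+o(1),\qquad\theta:=\nu(\Omega)\ge1-A_0\sigma-o(1).$$
Jensen's inequality on $\Omega$ and on its complement gives
$$\int\log\rho\,d\nu\ge\theta\log\frac\theta{|\Omega|}+(1-\theta)\log\frac{1-\theta}{A_0}.$$
The left side tends to $\mathcal W(0^+)+1<\infty$, so $k>0$. Let $l\to\infty$ and then $\sigma\to0$. ∎

*Proof of Theorem C.* Let $a=|B|$ at $s=1$. At that time $\rho=1/a$, so
$$-1-\log k\le\mathcal W(0^+)\le\mathcal W(1)=-\frac ka-\log a-\frac1a\int\big(\tfrac12\omega^2+|du|^2\big)dA\le-1-\log k.$$
The last inequality uses $\log(k/a)\le k/a-1$.

Equality therefore holds throughout. So $\omega=0$ and $du=0$ at $s=1$, and the right side of (3.4) vanishes. Since $\varphi$ is constant at $s=1$, this gives $K=-\frac12$. Rescaling gives the corresponding conclusions at every time. Thus $\xi$ is parallel, $\operatorname{Ric}(\xi,\cdot)=0$, and locally $g_s=s\,h_1+dv^2$. ∎

## 4. One-dimensional limits

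If $\dim Y=1$, then locally $g_s=dr^2+\mathsf G_{ab}\,dx^adx^b$, where the $\partial_{x^a}$ span $\mathfrak g$. Put $w=\frac12\log\det\mathsf G$. The form $dw$ is globally defined on $X$.

**Lemma 4.1.** *We have $|\operatorname{Ric}+\nabla^2w|\le\frac2{3s}$.*

*Proof.* Let a prime denote $\partial_r$. Put $\mathsf S=\frac12\mathsf G^{-1}\mathsf G'$, $\mathsf T=\mathsf S'$ and $E=|\mathsf S|^2$.

The Ricci tensor has no mixed terms, so the orthogonal splitting does not depend on time. It equals $-w''-E$ in the $r$ direction and $-\mathsf T-w'\mathsf S$ along the orbits. Therefore
$$\operatorname{Ric}+\nabla^2w=(-E)\oplus(-\mathsf T).$$

Let $\mathcal D=\partial_s-w'\partial_r$. The flow equations become $\frac12\mathsf G^{-1}\mathcal D\mathsf G=\mathsf T$ and $[\mathcal D,\partial_r]=-E\partial_r$. They imply
$$\mathcal D\mathsf S=\mathsf T'+2[\mathsf S,\mathsf T]-E\mathsf S,\qquad\mathcal D\mathsf T=\mathsf T''+2[\mathsf S,\mathsf T']-E'\mathsf S-2E\mathsf T.$$
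On invariant functions the heat operator is $\Box=\partial_s-\Delta_X=\mathcal D-\partial_r^2$. With $\nabla_r=\partial_r+[\mathsf S,\cdot\,]$ we obtain
$$\Box E=-2E^2-2|\mathsf T|^2,$$
$$\Box|\mathsf T|^2=-2|\nabla_r\mathsf T|^2-2|[\mathsf S,\mathsf T]|^2-(E')^2-4E|\mathsf T|^2.$$
The first equation underlies the energy estimate of [LS]. The second gives $\Box|\mathsf T|\le-2E|\mathsf T|$ weakly, by Kato's inequality. So $q=E+|\mathsf T|$ satisfies
$$\Box q\le-2\big(E^2+E|\mathsf T|+|\mathsf T|^2\big)\le-\tfrac32q^2.$$
By (2.1), $q$ is bounded on compact time intervals. The maximum principle gives $q\le\frac2{3(s-s_0)}$ for $0<s_0<s$. Let $s_0\to0$. ∎

The trace of this tensor on any plane is therefore at least $-\frac{2\sqrt2}{3s}$. We will use that $\frac{2\sqrt2}3<\frac{19}{20}$.

## 5. The global picture

Let $t_i\to\infty$. We pass to subsequences freely. Choose a maximal family of mutually diverging sequences of base points whose limits have dimension at least 2. This family is finite by Proposition 2.3(d), since areas of hyperbolic 2-orbifolds are bounded below.

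From now on $Y=H\sqcup B$ denotes the union of these limits. Here $B$ is a possibly disconnected orbifold of curvature $-\frac12$. Let $Y(R)=H(R)\sqcup B(R)$ be the truncation at depth $R$ beyond fixed cusp cross-sections, which for $H$ are $\{z=1\}$. Put $N_i(R)=p_i^{-1}(Y(R))$.

**Lemma 5.1.** *(a) For large $i$, the closure of $M\setminus N_i(0)$ is a union of copies of $T^2\times I$ and twisted $I$-bundles. It is foliated by incompressible tori and the central Klein bottles. On each $N_i(R)$ the leaves are eventually the preimages of the cusp cross-sections. If $x_i$ leaves every $N_i(R)$, then its limits are one-dimensional, and the lifted foliations converge smoothly to the orbit foliation.*

*(b) There is a partition $B=\bigsqcup_jB_j$ into unions of components with $|B_j|=4\pi|\chi(O_j)|$. For fixed $R$ and large $i$, there is a diffeomorphism $\Theta_i\simeq\mathrm{id}$ of $M$ such that $\Theta_i\iota_{t_i}$ is the inclusion on $H(R)$, and $\Theta_i$ maps $p_i^{-1}(B_j(R))$ into $S_j$, taking fibres to fibres.*

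*Proof.* (a) On $N_i(R_i)$ use the preimages of the cross-sections, where $R_i\to\infty$ so slowly that the asserted convergence holds there.

Outside $N_i(R_i-10)$ all limits are one-dimensional, by maximality. By Proposition 2.3(c), this part of $M$ is covered by chains of unit-size regions, each fibred by a function close to the arclength coordinate of a limit. On an overlap, two such functions agree up to an isometry of $\mathbb R$ and an error that is $o(1)$ in every $C^k$. The same holds for the depth function at the ends of a chain. Interpolating with cutoff functions glues the fibrations. The chains cannot cover $M$, since $\pi_1M$ is not virtually solvable.

(b) By (a), $M$ is cut along incompressible tori and Klein bottles into hyperbolic pieces and Seifert pieces with hyperbolic base. Delete each cutting surface across which the adjacent Seifert fibrations extend. The result is the geometric decomposition.

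Each deletion adds to the base an annulus, a Möbius band, or a disc with two cone points of order 2. All of these have $\chi=0$. So the union $B_j$ of the components belonging to $S_j$ has $\chi(B_j)=\chi(O_j)$, and Gauss–Bonnet gives its area. The map $\Theta_i$ comes from isotopy extension along $\iota_t$ and from the uniqueness of the decomposition and of these Seifert fibrations [AFW, Chapter 1], [S, §3]. ∎

**Lemma 5.2.** *Given $L_0\ge1$, there is a constant $C$ with the following property. For all large $R$, all sufficiently large $i$, and $1\le L\le L_0$, there is a diffeomorphism*
$$\Xi_i:(M,\bar g_{t_i})\to(M,\bar g_{Lt_i}),$$
*isotopic to the identity relative to $N_i(R)$, that multiplies areas by at most $C$ everywhere and by at most $L^{-1/20}$ outside $N_i(R+C)$.*

*Proof.* For $1\le s\le L_0$, let $w_{i,s}(x)$ be the logarithm of the $g_s^i$-area of the leaf through $x$, with Klein bottles counted twice. By the variation formulas for area, its first two derivatives are expressed by leaf averages of local quantities. In every limit these quantities converge to functions that are constant on the leaves.

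Hence $\nabla w_{i,s}$ and $\nabla^2w_{i,s}$ converge to the corresponding tensors of the cusps of $Y$ or of the one-dimensional limits. They are therefore uniformly bounded. By Lemma 4.1 and compactness, for large $R$ and $i$,
$$-\operatorname{tr}_\Pi\big(\operatorname{Ric}+\nabla^2w_{i,s}\big)\le\frac{19}{20s} \tag{5.1}$$
for all tangent planes $\Pi$ outside $N_i(R)$.

Let $\eta$ be a cutoff with bounded gradient that is $0$ on $N_i(R)$ and $1$ outside $N_i(R+1)$. Let $\Xi_i$ be the flow of $-\eta\nabla w_{i,s}$ from $s=1$ to $s=L$. Its displacement and distortion are bounded independently of $R$.

For suitable $C$, trajectories that start outside $N_i(R+C)$ stay in $\{\eta=1\}$. Along them, the left side of (5.1) is the logarithmic derivative of the area element. So $g^i_s$-area grows by a factor of at most $L^{19/20}$. Finally, $\bar g_{Lt_i}=L^{-1}g^i_L$. ∎

Now let $f_i:V\to M$ have $\bar g_{t_i}$-area $a_i$. Push its area measure forward to $Y$ by $p_if_i$, where this is defined, and divide by $a_i$. (Take the zero measure if $a_i=0$.) A subsequence converges vaguely to a measure $m$ on $Y$ of mass at most 1.

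Since $m$ is finite, the transition region between depths $R$ and $R+C$ has arbitrarily small measure when $R$ is large. Thus, given $\varepsilon>0$ and $L_0$, for large $R$ and then large $i$,
$$\operatorname{area}_{\bar g_{Lt_i}}\big(\Xi_if_i\text{ outside }N_i(R)\big)\le L^{-1/20}\operatorname{area}_{\bar g_{t_i}}\big(f_i\text{ outside }N_i(R)\big)+\varepsilon a_i. \tag{5.2}$$

**Corollary 5.3.** *Given $\varepsilon>0$ and $L_0$, we have $\bar A(Lt)\le(1+\varepsilon)\bar A(t)+\varepsilon$ for all large $t$ and $1\le L\le L_0$.*

*Proof.* Along any sequence $t_i\to\infty$, apply (5.2) with $\varepsilon/2$ to almost minimizing maps. On $N_i(R)$ the limit flows are $sg_H$ and $sh+dv^2$, so there $\bar g_{Lt_i}\le(1+o(1))\bar g_{t_i}$, uniformly in $L$. ∎

## 6. The lower bound

For a function $\zeta(z)$, let $\hat\zeta$ be the map that replaces $z$ by $\zeta(z)$. Consider a bivector in a cusp. Let $J_1$ and $J_2$ be the norms, for $dz^2+g_{\rm flat}$, of its components with and without $\partial_z$. Its image under $\hat\zeta$ has $g_H$-norm
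$$\big(4\zeta'(z)^2J_1^2+\zeta(z)^4J_2^2\big)^{1/2}. \tag{6.1}$$
So $\hat\zeta$ multiplies $g_H$-area by at most $\max(|\zeta'|,\zeta^2/z^2)$.

Take any sequence $t_i\to\infty$ and a small $\varepsilon>0$. Choose $R$ so large that:

- $|B_j(R)|\ge(1-\varepsilon)|B_j|$ for every $j$;
- there is a smooth function $\zeta\le z$, with $0\le\zeta'\le1+\varepsilon$, that vanishes on $[0,e^{-R/2}]$ and equals $z$ near 1.

Applying $\zeta$ on all sides of $\mathcal T$ gives a smooth map $\hat\zeta\simeq\mathrm{id}$ of $M$.

For large $i$, $p_i$ multiplies areas on $N_i(R)$ by at most $1+\varepsilon$. Let $f\simeq f_0$. By Sard's theorem and the area formula, there are nonsingular points $y_j\in B_j(R)$ that are regular values of $p_if$ on every simplex and satisfy
$$(1+\varepsilon)\operatorname{area}_{\bar g_{t_i}}f\ge\operatorname{area}_{g_H}\big(p_if\text{ over }H(R)\big)+\sum_j|B_j(R)|\;\#(p_if)^{-1}(y_j).$$
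After an isotopy supported in the $S_j$, we may assume that $\Theta_i$ takes $p_i^{-1}(y_j)$ to $c_j$. Then
$$\mathcal A[f_0]\le\mathcal A(\hat\zeta\,\Theta_if)\le\frac{1+\varepsilon}{1-\varepsilon}\operatorname{area}_{\bar g_{t_i}}f.$$
Hence $\liminf_{t\to\infty}\bar A(t)\ge\mathcal A[f_0]$.

## 7. The upper bound

A nearly optimal map for $\mathcal A$ may have very large area in the necks and along the short fibres. We will move it by diffeomorphisms so that this excess decays.

### 7.1. The model map

Fix $0<\varepsilon<\frac1{10}$ and $f_*\simeq f_0$ with $\mathcal A(f_*)<\mathcal A[f_0]+\varepsilon$. Put $n_j=\#f_*^{-1}(c_j)$.

We may assume that $f_*$ is transverse to $\mathcal T$ on every simplex. Indeed, by (6.1) the $g_H$-area element is bounded, and it tends to 0 as a plane approaches a tangent plane of $\mathcal T$. So $\mathcal A$ is continuous under $C^1$-small perturbations, by dominated convergence.

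By transversality, the $g_{\rm flat}$-length $\ell(z)$ of the slice of $f_*$ at height $z$ is bounded for small $z$. Choose a small $z_0$ with $4z_0\sup_{z\le2z_0}\ell(z)\le\varepsilon$, and put $H_*=H\setminus\{z<z_0\}$.

A *push* is a diffeomorphism $\hat\zeta$ of $H$ such that $\zeta\le z$, and $\zeta=z$ both near $0$ and for $z\ge2z_0$. A composition of pushes is a push. By (6.1) and the coarea formula, every push satisfies
$$\operatorname{area}_{g_H}(\hat\zeta f_*)\le\operatorname{area}_{g_H}(f_*)+2\int_0^{2z_0}\zeta'\ell\,dz\le\operatorname{area}_{g_H}(f_*)+\varepsilon. \tag{7.1}$$

### 7.2. Marked points and good diffeomorphisms

For a point $y$ of a 2-orbifold, let $\operatorname{inj}(y)$ be the radius of the largest embedded nonsingular ball about $y$. By the Kazhdan–Margulis theorem there is $r\in(0,\frac1{10})$ such that every complete finite-area orbifold of curvature $-\frac12$ has a point with $\operatorname{inj}\ge4r$.

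Among all pointed limits of Proposition 2.3, let $\mathcal K$ consist of the two-dimensional ones with $\operatorname{inj}\ge4r$ at the base point. Let $\mathcal K'$ consist of those that are not two-dimensional or have $\operatorname{inj}\le3r$. These sets are disjoint and compact in the pointed Gromov–Hausdorff topology.

Let $P_t$ be a maximal 1-separated set of points $x$ for which $(M,\bar g_t,x)$ is closer to $\mathcal K$ than to $\mathcal K'$. In the setting of §5, $P_{t_i}$ subconverges to a finite 1-separated subset of $\{\operatorname{inj}>3r\}\subset B$ that meets every component of $B$. The same holds for $P_{Lt_i}$ with $L$ fixed, because $\bar g_{Lt_i}$ is uniformly bilipschitz to $\bar g_{t_i}$ and induces the same limit metric on $B$.

Near $P_t$, call the direction of a shortest noncontractible loop at a point *vertical*. The lifted fibres converge smoothly to straight lines. So along sequences these loops are homotopic to the fibres of $p_i$, and their tangent lines approach the fibre direction. Each such loop is freely homotopic to $c_j^{\pm1}$ for exactly one $j$, since fibres of distinct geometric pieces are not homotopic. We call $j$ the *type* of the point.

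A diffeomorphism $\Phi\simeq\mathrm{id}$ of $M$ is **good at time $t$** if the following two conditions hold.

- **(G1)** On $H_*$ we have $\Phi^{-1}\iota_t=\hat\lambda^{-1}$ for some push $\hat\lambda$.
- **(G2)** Let $x\in P_t$ have type $j$. The preimage under $\Phi f_*$ of the $\bar g_t$-ball of radius $r$ about $x$ misses the 1-skeleton. On this preimage $\Phi f_*$ is an immersion whose tangent planes make an angle of at least $\pi/4$ with the vertical directions. Exactly $n_j$ points of $V$ map to a shortest noncontractible loop at $x$.

Suppose that (G2) holds at the times $t_i$, and that marked points converge to $y\in B_j$. For large $i$, the map $p_i\Phi f_*$ is a proper local diffeomorphism over the disc of radius $r/2$ about $y$. Its sheets are meridian discs. The shortest loop crosses them all in the same direction, so it meets each exactly once. Thus $p_i\Phi f_*$ is an $n_j$-sheeted covering of that disc. Conversely, $n_j$ such sheets meet the loop in $n_j$ points.

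**Lemma 7.1.** *Good diffeomorphisms exist at arbitrarily large times.*

*Proof.* Take $t_i\to\infty$ with $P_{t_i}\to P$. For large $R$ and $i$, the map $\Theta_i^{-1}$ satisfies (G1). We modify it in the Seifert pieces.

In a thin fibred neighbourhood $D^2\times S^1$ of $c_j$, the map $f_*$ consists of $n_j$ graphs over $D^2$, all missing one meridian disc. Choose disjoint closed subdiscs of $D^2$, one for each $y\in P\cap B_j$. A fibre-preserving isotopy of $S_j$, followed by $\Theta_i^{-1}$, takes the solid tori over them to the solid tori over the $2r$-discs about these points $y$.

Each of the latter solid tori has an almost horizontal section, copied from the product limit. An isotopy along the fibres squeezes the $n_j$ graphs $C^1$-close to that section. This gives (G2). ∎

### 7.3. The contraction step

**Proposition 7.2.** *There is $L_0$ with the following property. Suppose that $t\ge L_0$ and $\Phi$ is good at time $t$. Then there are $L\in[2,L_0]$ and a diffeomorphism $\Phi'$, good at time $Lt$, with*
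$$\operatorname{area}_{\bar g_{Lt}}(\Phi'f_*)\le\mathcal A(f_*)+2\varepsilon+7\varepsilon\operatorname{area}_{\bar g_t}(\Phi f_*). \tag{7.2}$$

*Proof.* Otherwise there are times $t_i\ge i$ and good diffeomorphisms $\Phi_i$ for which the conclusion fails for every $L\in[2,i]$. Put $f_i=\Phi_if_*$, and let $Y$, $a_i$ and $m$ be as in §5.

By a diagonal argument we may assume that $P_{t_i}\to P$, and that $P_{Lt_i}\to P^L$ for every integer $L\ge2$. The sets $P^L$ lie in the compact set $\{\operatorname{inj}\ge3r\}\subset B$. So $P^L\to P'$ along a sequence of integers $L\to\infty$.

Let $U$ be the open $r/2$-neighbourhood of $P$, and let $D'$ be the closed $2r$-neighbourhood of $P'$. Both are disjoint unions of nonsingular discs, and $U$ meets every component of $B$.

*Step 1: a diffeomorphism of $B$.* We construct $\beta$, the time-one map of a compactly supported time-dependent vector field on $B$, such that
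$$\beta(U)\supset D',\qquad\int_{B\setminus U}\operatorname{Jac}\beta\;dm\le\varepsilon. \tag{7.3}$$
First isotope $D'$ into $U$. The inverse $\beta_1$ of the resulting diffeomorphism satisfies $\beta_1(U)\supset D'$.

Next choose a smooth function $J>0$ with these properties:

- $J-1$ has compact support in $B\setminus D'$;
- $J\le1$ on $B\setminus\beta_1(U)$, and $J$ is very small on a large compact part of this set;
- $\int(J-1)\,dA=0$ on each component of $B$.

The last condition can be arranged by adjusting $J$ in $\beta_1(U)\setminus D'$. Removing $D'$ disconnects no component, so $J-1$ is the divergence of a vector field compactly supported in $B\setminus D'$. Moser's argument [M] then gives a compactly supported isotopy of $B\setminus D'$ ending in a map $\beta_2$ with Jacobian $J$. Since $m$ is finite, $\beta=\beta_2\beta_1$ satisfies (7.3) for a suitable choice of $J$.

*Step 2: a push.* Choose $z_1<z_0$ such that $\{z\le z_1\}\subset H$ has $m$-measure at most $\varepsilon$. Choose a push $\hat\zeta$ whose area factor is at most 1 on $(0,z_0]$ and at most $\varepsilon$ on $[z_1,z_0]$. For example, let $\zeta'$ drop from 1 to $\varepsilon/2$ at a height much smaller than $\varepsilon z_1$, and let $\zeta$ return to the identity on $[z_0,2z_0]$.

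*Step 3: choice of $L$ and $R$.* Fix an integer $L\ge2$ such that $P^L$ lies within $r/2$ of $P'$ and
$$L^{-1/20}\le\varepsilon,\qquad L^{-1/2}\big(\sup|d\beta|+\sup|d\beta^{-1}|\big)\le\varepsilon.$$
Then fix $R$ so large that (5.2) holds and the interior of $Y(R)$ contains $H_*$, $\overline U$ and the supports of the isotopies above.

*Step 4: the new diffeomorphism.* By Theorem 2.2, the almost isometries $\iota_{t_i}^{-1}\iota_{Lt_i}$ converge to the identity, smoothly on compact sets. Extend their restrictions to $H_*$ to diffeomorphisms $\kappa_i$, supported in the interior of $H(R)$, that converge to the identity in $C^1$.

Define a diffeomorphism $\Psi_i$ of $M$ in three parts:

- over $H(R)$ it is $\iota_{t_i}\kappa_i\hat\zeta\,\iota_{t_i}^{-1}$;
- over $B(R)$ it is the time-one map of the horizontal lift, under $p_i$, of the vector field generating $\beta$;
- outside $N_i(R)$ it is $\Xi_i$.

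This map is isotopic to the identity. Put $\Phi_i'=\Psi_i\Phi_i$.

The limit flow over $B$ is locally the product $sh+dv^2$. So over $B(R)$ the differential of $\Psi_i:(M,\bar g_{t_i})\to(M,\bar g_{Lt_i})$, written in horizontal and vertical components, converges uniformly to
$$d\beta\oplus L^{-1/2}. \tag{7.4}$$

*Step 5: $\Phi_i'$ is good.* Since $\hat\zeta^{-1}(H_*)\subset H_*$, on $H_*$ we have
$$(\Phi_i')^{-1}\iota_{Lt_i}=\Phi_i^{-1}\iota_{t_i}\hat\zeta^{-1}=(\hat\zeta\hat\lambda_i)^{-1}.$$
This is (G1).

For large $i$, the $r$-balls about $P_{Lt_i}$ lie over $D'\subset\beta(U)$. Over $U\cap B_j$, the map $f_i$ consists of $n_j$ sheets of slope at most $1+o(1)$. The map $\Psi_i$ covers $\beta$, and by (7.4) it takes them to $n_j$ sheets of slope at most $\varepsilon+o(1)$. This gives (G2).

*Step 6: the area.* Divide $V$ into four parts according to the image under $f_i$. We bound the contribution of each part to the $\bar g_{Lt_i}$-area of $\Psi_if_i$.

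1. Over $H_*$, (G1) and (7.1) give at most $\operatorname{area}_{g_H}(f_*)+\varepsilon+o(1)$.

2. Over $H(R)\setminus H_*$, Step 2 gives at most $(2\varepsilon+o(1))a_i$.

3. Outside $N_i(R)$, (5.2) gives at most $2\varepsilon a_i$.

4. Over $B(R)$, (7.4) shows that the area of a plane $\Pi$ is multiplied by at most
$$\operatorname{Jac}\beta\cdot\operatorname{Jac}(p_i|_\Pi)+\varepsilon+o(1).$$
Over $U$, the first term integrates to $\sum_jn_j|\beta(U\cap B_j)|\le\sum_jn_j|B_j|$. Over the compact set $B(R)\setminus U$ it contributes at most $(\varepsilon+o(1))a_i$, by (7.3). So this part contributes at most
$$4\pi\sum_jn_j|\chi(O_j)|+(2\varepsilon+o(1))a_i.$$

Adding the four bounds gives (7.2) for large $i$, a contradiction. ∎

*End of the proof of Theorem A.* Start with Lemma 7.1 and iterate Proposition 7.2. This gives times $T_l$ with $2\le T_{l+1}/T_l\le L_0$ and
$$\limsup_{l\to\infty}\bar A(T_l)\le\frac{\mathcal A[f_0]+3\varepsilon}{1-7\varepsilon}.$$
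By Corollary 5.3, the same bound holds for $\limsup_{t\to\infty}\bar A(t)$. Let $\varepsilon\to0$ and combine this with §6. ∎

## 8. Boundary values and the sharp constant

Let $V_0\subset V$ be a subcomplex, for example $\partial V$, with $f_0(V_0)\subset H$. Choose the cusps so that $f_0(V_0)\subset H(0)$. For large $t$, let $I_t\simeq\mathrm{id}$ be a diffeomorphism of $M$ that agrees with $\iota_t$ on $H(0)$.

**Theorem A′.** *Let $A^{\rm rel}(t)$ be the infimal $g_t$-area of maps homotopic to $I_tf_0$ relative to $V_0$. Then*
$$\lim_{t\to\infty}A^{\rm rel}(t)/t=\inf\{\mathcal A(f):f\simeq f_0\text{ relative to }V_0\}.$$

*Proof.* The fundamental group of a hyperbolic piece has trivial centralizer in $\pi_1M$. Indeed, it fixes exactly one vertex of the Bass–Serre tree and has trivial centre. Since $M$ is aspherical, it follows that a self-map of $M$ that is homotopic to the identity and fixes $H(0)$ pointwise is homotopic to the identity relative to $H(0)$.

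This applies to $\hat\zeta\Theta_iI_{t_i}$ in §6, and to $I_t^{-1}\Phi$ for every good $\Phi$ in §7. So all competitors constructed there lie in the correct relative homotopy classes. In Corollary 5.3, compose also with the corrections $\iota_{t_i}\kappa_i\iota_{t_i}^{-1}$ of Step 4, whose distortion tends to 1. The proofs are otherwise unchanged. ∎

*Proof of Corollary B.* We use Gromov–Thurston straightening. Give each $O_j$ a complete finite-area metric of curvature $-\frac12$. Then $|O_j|=4\pi|\chi(O_j)|$, and geodesic triangles, including ideal ones, have area at most $2\pi$. Let $O_j'$ be $O_j$ with sufficiently small cusp neighbourhoods removed. We construct $f\simeq f_0$ such that the projections of each face to the $O_j'$ have total area at most $2\pi$.

If $\mathcal T=\emptyset$, straighten the equivariant map $\tilde V\to\mathbb H^2$. Then lift it through $\tilde M\to\mathbb H^2$, whose fibres are contractible.

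Otherwise let $N$ be the neighbourhood of $\mathcal T$ that lies over the removed cusps. Move the vertices into $\mathcal T$. Homotope each edge to a path that alternates between paths in $N$ and lifts of truncated cusp-to-cusp geodesics, using as few geodesics as possible.

The lifted pieces and the lifted components of $N$ form a tree, in which the three edges of a lifted face trace a tripod. In each piece on a leg, two of the edges project to the same geodesic. If the centre is a piece, the three edges bound an ideal triangle there. The lifted fibres and the lifted components of $N$ are contractible. So we can fill the legs inside $N$ and over the geodesics, with zero projected area. The centre is filled inside $N$ or by a section over the truncated ideal triangle.

In either case, averaging over regular values gives regular fibres $c_j'$ with
$$\sum_j|O_j'|\;\#f^{-1}(c_j')\le2\pi n.$$
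Smooth $f$ away from these fibres and isotope them to the $c_j$. Letting the removed cusps shrink gives $\mathcal A[f_0]\le2\pi n$.

For sharpness, let $M=\Sigma\times S^1$ with $\Sigma$ orientable of genus at least 2. Let $V=\Sigma\times\{\mathrm{pt}\}$, triangulated with $v$ vertices. Every map in this homotopy class meets the fibre, and the inclusion meets it once. Hence
$$\lim A(t)/t=4\pi|\chi(\Sigma)|=2\pi(n-2v).$$
Triangular embeddings of complete graphs [R] make $v/n$ arbitrarily small. ∎
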